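\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{main}[lemma]{Main theorem}
\newtheorem{key}[lemma]{Key lemma}
\newcommand{\parbf}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\RR}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\asc}{asc}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Gauss formula for continuous surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a surface in $\RR^3$ that is locally the graph of a continuous function and has finite area.
Assume that its height functions have, on average, finitely many local extrema.
We show that the Theorema Egregium holds for it: away from isolated spikes, its length metric has bounded integral curvature, and the intrinsic and extrinsic curvature measures coincide.
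\end{abstract}

\section{Introduction}

\parbf{Main result.}
Let $\Sigma$ be a smooth surface in $\RR^3$.
Each unit vector $\nu$ defines a height function $h_\nu(x)=\langle\nu,x\rangle$ on $\Sigma$.
Assign index $1$ to its extrema, $-1$ to its saddles, and $0$ to its regular points.
Then Gauss's theorem takes the form
\begin{equation}\label{eq:gauss}
\int_B K=\tfrac12\int_{\Sph^2}\sum_{x\in B}\ind_\nu(x)\,d\nu .
\end{equation}
The left side is determined by the length metric, and the right side by the way planes cut the surface.
We prove that this formula survives when no derivatives are available.
For that we have to say what is meant by a surface, by the index, and by the intrinsic curvature.

A set $\Sigma\subset\RR^3$ will be called a \emph{surface} if each of its points has a neighborhood in $\Sigma$ that is, in some Cartesian coordinates, the graph of a continuous function over an open plane set.

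Given neighborhoods $V\subset U$ of $x\in\Sigma$, let $\asc(U,V)$ be the number of components of $\{h_\nu>h_\nu(x)\}\cap U$ that meet $V$.
The number of \emph{ascents} from $x$ is
\[\asc(x)=\sup_U\,\inf_V\,\asc(U,V).\]
Set $\ind_\nu(x)=1$ if $x$ is a local extremum of $h_\nu$, and $\ind_\nu(x)=1-\asc(x)$ otherwise.
Points of nonzero index will be called \emph{critical}.
For generic $\nu$, this is the usual index on smooth surfaces and Banchoff's index \cite{Ban} on polyhedral ones.

The \emph{positive} and \emph{negative extrinsic curvatures} of a Borel set $B\subset\Sigma$ are
\[\mu^\pm(B)=\tfrac12\int_{\Sph^2}\sum_{x\in B}\max\{0,\pm\ind_\nu(x)\}\,d\nu .\]
Thus $\mu^+$ just counts local extrema.
A point $x$ is a \emph{spike} if it is a local extremum of almost every height function; equivalently, $\mu^+\{x\}=2\pi$.
The tip of the graph of $\sqrt{|y|}$ is an example.
If $\mu^+$ is locally finite, then the spikes form a closed discrete set.
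Lipschitz graphs have no spikes.

Finally, intrinsic curvature is understood as the curvature measure $\omega$ of a metric of bounded integral curvature in the sense of Alexandrov; see Section~\ref{sec:defs}.

\begin{main}\label{thm:main}
Assume that the area and the measure $\mu^+$ of a surface $\Sigma\subset\RR^3$ are locally finite. Then the following holds.
\begin{enumerate}
\item[(a)] For almost every $\nu$, the critical points of $h_\nu$ have finite indices and do not accumulate in $\Sigma$. The measure $\mu^-$ is locally finite.
\item[(b)] Away from the spikes, the length metric of $\Sigma$ has bounded integral curvature, and
\[\omega=\mu^+-\mu^-.\]
\end{enumerate}
\end{main}

Nothing is assumed about the saddle points or about the length metric; even the continuity of this metric is part of the conclusion.
Neither hypothesis can be removed.
A cylinder over a nonrectifiable graph has $\mu^+=0$, but some of its distances are infinite.
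On the other hand, by the Nash--Kuiper theorem \cite{Kui}, every continuous Riemannian metric appears locally on a $C^1$ surface.

The search for the most general surfaces that admit Gauss's theory was started by Alexandrov \cite{A58}.
He proved the formula for convex surfaces \cite{A48} and showed that graphs of differences of convex functions have bounded integral curvature \cite{A49}.
Pogorelov \cite[Chapter IX]{Pog} extended Gauss's theorem to $C^1$ surfaces whose spherical image has finite area, counted with multiplicity; see also Shefel \cite{Sh75}.
His theory is the closest predecessor of our result, and it is still the standard tool in questions of low regularity \cite{GHRS,NN,Pak}.
It rests on the continuity of the normal, so it covers neither polyhedra nor general convex surfaces.
Nonsmooth surfaces of bounded extrinsic curvature were considered by Bakelman \cite{Bak}, and by Burago and Shefel \cite{Bur,BS68}, who proved inequalities of isoperimetric type for them.
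The idea of assuming only that $\mu^+$ is finite comes from the work of Burago and Shefel; see their survey \cite{BS92}.
To our knowledge, the equality $\omega=\mu^+-\mu^-$ is new already for Lipschitz graphs.

The main theorem puts the classes of Alexandrov and Pogorelov under one statement.
In fact, it applies to every uniform limit of smooth graphs with bounded area and bounded $\int K^+$; see Section~\ref{sec:last}.
The mean curvature of such a limit need not be a measure; examples include the cones over arbitrary rectifiable graphs.

Another case of interest is that of \emph{saddle} surfaces, from which no plane cuts off a compact piece.
Shefel \cite{Sh64} proved that saddle graphs are nonpositively curved; see also \cite[Chapter 4]{AKP}.
Petrunin and Stadler \cite{PS} proved the same for metric-minimizing discs, even in $\mathrm{CAT}(0)$ spaces; their paper was our starting point.
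These theorems give the sign of the curvature.
For graphs in $\RR^3$ we now get its value.

\begin{cor}\label{cor:saddle}
If a saddle surface has locally finite area, then $\omega=-\mu^-$.
In particular, its length metric is flat if and only if almost every height function has no critical points.
\end{cor}

\parbf{Structure of the paper.}
Section~\ref{sec:defs} fixes notation and lists the results that we quote.

In Section~\ref{sec:taut} we approximate the surface by smooth graphs without adding area or positive curvature.
These graphs come from an obstacle problem.

The main difficulty is the negative curvature.
Unlike strict extrema, saddles are not stable: a uniformly small perturbation can move a saddle far along a level curve.
The key lemma in Section~\ref{sec:key} shows that this is unlikely for a random height function, provided that the areas converge.
Its proof uses the monotonicity of superlevel sets when a plane turns around a line.
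In Section~\ref{sec:ext} we deduce that the curvatures of the approximations converge to $\mu^+-\mu^-$.

Section~\ref{sec:iso} contains an isoperimetric inequality.
In Section~\ref{sec:int} we pass to the limit of the smooth metrics and use this inequality to show that $\Sigma$ has no shortcuts invisible to the approximations.

The proof is assembled in Section~\ref{sec:proof}.
The last section discusses special cases and the limits of the method.

\section{Definitions}\label{sec:defs}

\parbf{Graphs.}
The main theorem is local.
So we fix an open set $\Omega\subset\RR^2$ and a continuous function $f\colon\Omega\to\RR$ whose graph satisfies its hypotheses.
We identify the graph with $\Omega$ by $s(y)=(y,f(y))$.
Height functions $h_g=\langle g,s\rangle$ will be considered for all $g\in\RR^3\setminus\{0\}$; indices depend only on the direction of $g$.

For a compact set $Q\subset\Omega$, the convex function $g\mapsto\max_Q h_g$ is differentiable almost everywhere, and at such $g$ the maximum point is unique.
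Applying this to countably many discs, we see that \emph{for almost every $g$ all local extrema of $h_g$ are strict}.

Parametrizing the upper hemisphere by slopes, we get
\begin{equation}\label{eq:slopes}
\mu^+(B)=\int_{\RR^2}\frac{\#\{\text{local extrema of $f-\langle p,\cdot\rangle$ in $B$}\}}{(1+|p|^2)^{3/2}}\,dp .
\end{equation}
For a smooth graph, $\mu^\pm$ have densities $K^\pm=\max\{0,\pm K\}$ with respect to area.

\parbf{Area.}
Local finiteness of area means that $f\in BV_{\mathrm{loc}}(\Omega)$.
The area measure $A$ on $\Omega$ is the variation of the vector measure $(Df,dy)$.
We use the following standard facts \cite[Chapters 2--3]{AFP}.
\begin{itemize}
\item The area over an open set is lower semicontinuous under locally uniform convergence.
\item Since $f$ is continuous, $A$ vanishes on rectifiable curves.
\item If $G\Subset\Omega$ is open and $A(\partial G)=0$, then the areas of the mollifications of $f$ over $G$ converge to $A(G)$.
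\item (Continuity theorem.) If vector measures on an open set converge weakly and their total variations converge to that of the limit, then the same holds for their images under any linear map of the target.
\end{itemize}

\parbf{Pass levels.}
Let $h$ be a continuous function on a closed rectangle $Q$.
For $a,b\in Q$ set
\[c_Q(a,b;h)=\sup_\gamma\,\min h\circ\gamma,\]
where $\gamma$ runs over the paths from $a$ to $b$ in $Q$.
This number is continuous in $(a,b,h)$, with the uniform topology on functions.
Two points of $\{h>c\}\cap Q$ lie in different components of this set if and only if $c_Q(a,b;h)\le c$.

In particular, $\asc(x)$ can be expressed through countably many such numbers, so the index is a Borel function of $(g,x)$.
Hence the integrands in the definition of $\mu^\pm$ are Lebesgue measurable.

\begin{lemma}\label{lem:distinct}
If rectangles $Q,Q'\subset\Omega$ are disjoint, $a,b\in Q$ and $a',b'\in Q'$, then $c_Q(a,b;h_g)\ne c_{Q'}(a',b';h_g)$ for almost every $g$.
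\end{lemma}

\begin{proof}
The function $c(g)=c_Q(a,b;h_g)$ satisfies $c(g+v)-c(g)\le\max_Q\langle v,s\rangle$.
So it is Lipschitz, and its gradient lies in the convex hull of $s(Q)$, hence in $Q\times\RR$.
The gradient of the other function lies in $Q'\times\RR$.
But two Lipschitz functions have equal gradients almost everywhere on the set where they coincide.
\end{proof}

\parbf{Bounded integral curvature.}
Let $\varphi$ be a difference of subharmonic functions on a plane domain, and suppose that all atoms of the measure $\omega=-\Delta\varphi$ are less than $2\pi$.
Then the length element $e^\varphi|dz|$ defines a continuous length metric.
A length metric on a surface has \emph{bounded integral curvature} if it is locally isometric to metrics of this type.
The measure $\omega$ does not depend on the chart.
By Reshetnyak's theorem \cite[\S7]{Res}, this agrees with the synthetic definition in \cite{AZ} for metrics without cusps.

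For a signed measure $\omega$ on the closed unit disc $\bar\DD$, set
\[P\omega(z)=-\tfrac1{2\pi}\int\log|z-\zeta|\,d\omega(\zeta).\]
If $\omega\ge0$ has mass $m>0$ and $q>0$, then Jensen's inequality gives
\begin{equation}\label{eq:jensen}
e^{qP\omega(z)}\le\tfrac1m\int|z-\zeta|^{-qm/2\pi}\,d\omega(\zeta).
\end{equation}
We need two classical results.
\begin{itemize}
\item (Convergence theorem \cite[7.3.1]{Res}.) Suppose that nonnegative measures $\omega_k',\omega_k''$ on $\bar\DD$ converge weakly to $\omega',\omega''$, that the atoms of $\omega'$ are less than $2\pi$, and that harmonic functions $\chi_k$ converge locally uniformly in $\DD$ to $\chi$.
Then on each smaller disc the distances defined by $\varphi_k=P(\omega_k'-\omega_k'')+\chi_k$ converge locally uniformly to the distance defined by $\varphi=P(\omega'-\omega'')+\chi$.
\item (Alexandrov's inequality \cite[\S2]{BZ}.) A Riemannian disc with boundary length $L$ satisfies $(4\pi-2\int K^+)\cdot\area\le L^2$.
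\end{itemize}

\section{Taut graphs}\label{sec:taut}

The following lemma replaces Shefel's procedure of cutting off hats \cite{Sh64}.
Its proof combines the regularization of Lasry and Lions \cite{LL} with a penalization in the manner of Lewy and Stampacchia \cite{LS}.

\begin{lemma}\label{lem:taut}
Let $G\Subset\Omega$ be a smooth domain, and let $w$ be a smooth function on $\bar G$ with $|w-f|<\eps$.
Then there is a smooth function $u$ on $\bar G$ such that $u=w$ on $\partial G$, $|u-f|<3\eps$, and the graph of $u$ satisfies
\[\area(u)<\area(w)+\eps,\qquad \int K^+<\mu^+(\bar G)+\eps .\]
\end{lemma}

\begin{proof}
The uniform norm, the area, and
\[\int K^+=\int_G\frac{(\det D^2u)^+}{(1+|\nabla u|^2)^{3/2}}\,dy\]
are continuous on $W^{2,2}(G)$.
Smooth functions with the boundary values of $w$ are dense among $W^{2,2}$ functions with these values.
So it suffices to find $u$ in $W^{2,2}(G)$.

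Choose a compact neighborhood $N\subset\Omega$ of $\bar G$ with $\mu^+(N)<\mu^+(\bar G)+\eps$.
Set
\begin{align*}
f_-(y)&=\max_{x\in N}\{f(x)-\Lambda|x-y|^2\}-2\eps,\\
f_+(y)&=\min_{x\in N}\{f(x)+\Lambda|x-y|^2\}+2\eps .
\end{align*}
If $\Lambda$ is large, then on $\bar G$ we have
\[f-2\eps\le f_-<w<f_+\le f+2\eps,\]
and the maximum and the minimum are attained only in the interior of $N$.
Note that $D^2f_-\ge-2\Lambda$ and $D^2f_+\le2\Lambda$.

Choose $\theta\in(0,1)$ with $\theta\int_G|\nabla w|^2<\eps$, and set
\[\Psi(p)=\sqrt{1+|p|^2}+\theta|p|^2,\qquad \mathcal Lu=\operatorname{div}\nabla\Psi(\nabla u).\]
Since $2\theta\le D^2\Psi\le3$, mollification shows that $\mathcal Lf_-\ge-C$ and $\mathcal Lf_+\le C$ weakly, where $C=12\Lambda$.
Let $u$ minimize the convex functional
\[\int_G\Psi(\nabla u)+C(f_--u)^++C(u-f_+)^+\]
on $w+W^{1,2}_0(G)$.
Comparison with $w$ gives $\area(u)<\area(w)+\eps$.

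The Euler--Lagrange equation says that $|\mathcal Lu|\le C$, that $\mathcal Lu=-C$ on $\{u<f_-\}$ and $\mathcal Lu\ge0$ on $\{u>f_-\}$, and that the symmetric statements hold for $f_+$.
Testing $\mathcal Lf_--\mathcal Lu$ against $(f_--u)^+$ and using the strict convexity of $\Psi$, we get $u\ge f_-$.
In the same way, $u\le f_+$.
The operator is uniformly elliptic and $\mathcal Lu$ is bounded, so $u\in W^{2,2}(G)$ by difference quotients \cite[Chapter 4]{LU}.

It remains to estimate $\int K^+$.
At almost every point $y$, the function $u$ has a second-order Taylor expansion \cite{CZ} and $\mathcal Lu=\operatorname{tr}(D^2\Psi\cdot D^2u)$.
Suppose that $D^2u(y)$ is negative definite at such a point, and set $p=\nabla u(y)$.
Then $\mathcal Lu(y)<0$, so, outside a null set, $u(y)=f_-(y)$.
Let $x$ realize the maximum that defines $f_-(y)$.
For small $v$ we have
\begin{align*}
u(y+v)&\ge f(x+v)-\Lambda|x-y|^2-2\eps,\\
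u(y+v)&\ge f(x)-\Lambda|x-y-v|^2-2\eps,
\end{align*}
with equalities at $v=0$.
By the first inequality, $x$ is a local maximum of $f-\langle p,\cdot\rangle$.
By the second, $p=2\Lambda(x-y)$; so $y$ is determined by $x$ and $p$.
Points with positive definite Hessian produce local minima in the same way.

Discard one more null set so that the area formula applies to $\nabla u$.
For almost every $p$, the number of remaining points with $\nabla u=p$ and $\det D^2u>0$ is at most the number of local extrema of $f-\langle p,\cdot\rangle$ in $N$.
By \eqref{eq:slopes}, $\int K^+\le\mu^+(N)$.
\end{proof}

Fix a point $o\in\Omega$ and an open round disc $D\Subset\Omega$ centered at $o$ with $\mu^+(\partial D)=0$.
Let $E(g)$ be the number of local extrema of $h_g$ in $D$.
For a smooth function $f_k$ on $\bar D$, we denote the corresponding objects by $s_k$, $h_{k,g}$, $A_k$ and $E_k$, and its Gauss curvature by $K_k$.

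\begin{prop}\label{prop:approx}
There are smooth functions $f_k$ converging to $f$ uniformly on $\bar D$ such that
\begin{enumerate}
\item[(a)] $A_k(D)\to A(D)$, and $A_k\to A$ weakly in $D$;
\item[(b)] $E_k\to E$ in $L^1(\Sph^2)$;
\item[(c)] for almost every line parallel to a coordinate axis and every segment $\sigma\subset D$ on it, the length of $s|_\sigma$ is finite and is the limit of the lengths of $s_k|_\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:taut} to mollifications of $f$.
We get
\[\limsup A_k(D)\le A(D),\qquad\limsup\int_{\Sph^2}E_k\le\int_{\Sph^2}E.\]
Lower semicontinuity of area gives (a).
A strict local extremum of $h_g$ is a limit of local extrema of $h_{k,g}$ of the same type.
Hence $\liminf E_k\ge E$ almost everywhere, and (b) follows.

By the continuity theorem, $\int_D\sqrt{1+(\partial_if_k)^2}$ converges to the total variation of $(D_if,dy)$ in $D$.
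These numbers are the integrals of the lengths of $s_k$ and $s$ over the chords of $D$ parallel to the $i$-th axis.
Length is lower semicontinuous, so these lengths converge in $L^1$.
After passing to a subsequence, they converge on almost every chord.
Using semicontinuity again, we get convergence on every segment of such a chord.
\end{proof}

We fix this sequence for the rest of the proof.
For each coordinate axis, we also fix a countable dense family of parallel lines that satisfy (c).
From now on, a \emph{rectangle} is a closed rectangle in $D$ with sides on these lines.

\section{Key lemma}\label{sec:key}

We will follow how the components of superlevel sets merge.
This bookkeeping is familiar from persistent homology \cite{CEH}, but no results from that theory are needed.

A smooth function is \emph{Morse} on a rectangle $Q$ if the following holds.
Its critical points in $Q$ are interior and nondegenerate.
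The critical points of its restrictions to the sides are nondegenerate and are not corners.
Its values at all these points and at the corners are distinct.

For almost every $g$, the function $h_{k,g}$ is Morse on $Q$.
The first two conditions follow from Sard's lemma.
For the last one, note that the value at such a point $x$ is locally a smooth function of $g$ with gradient $s_k(x)$, and these gradients are distinct.

Let $h$ be Morse on $Q$.
The \emph{height} of a component $H$ of $\{h>c\}\cap Q$ is $\max_Hh-c$, and its \emph{summit} is the point of maximum.
A point $x\in Q$ is a \emph{pass} in $Q$ if it lies in the closures of two different components of $\{h>h(x)\}\cap Q$.
These two components are the \emph{hills} of $x$.
A pass is either a saddle or a critical point of the restriction to a side.
As $c$ decreases, the components of $\{h>c\}\cap Q$ merge only at passes, two at a time.

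Let $\sigma$ be a side of $Q$ and $\eps\in(0,\infty]$.
A pass will be called \emph{$(\sigma,\eps)$-low} if its hills can be labeled $H,H'$ so that $H$ has height at most $\eps$ and one of the following holds:
\begin{enumerate}
\item[(i)] the summit of $H$ lies on $\sigma$, and $H'$ is higher than $H$;
\item[(ii)] $H$ meets $\sigma$, and $H'$ either meets $\sigma$ or has height greater than $\eps$.
\end{enumerate}
Denote by $N_k(g;Q,\sigma,\ell,\eps)$ the number of $(\sigma,\eps)$-low passes of $h_{k,g}$ in $Q$ at distance at least $\ell$ from $\sigma$.
Set $W=[-1,1]^3$.

\begin{key}\label{lem:key}
For any $Q$, $\sigma$ and $\ell>0$, the number
\[\limsup_{k\to\infty}\int_WN_k(g;Q,\sigma,\ell,\eps)\,dg\]
is finite for each $\eps\in(0,\infty]$ and tends to zero as $\eps\to0$.
\end{key}

\begin{proof}
We may assume that the distance from $y\in Q$ to $\sigma$ is $t(y)=y_1-\mathrm{const}$.
Write $g=(\tau,g_2,g_3)$.
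Up to an additive constant, $h_{k,g}$ equals
\[h^\tau=\xi_k+\tau t,\qquad\text{where}\qquad\xi_k=g_2y_2+g_3f_k .\]
Choose $C$ such that $|h^\tau|<C$ on $Q$ for all $k$ and all $g\in W$.
Let $n_k(c,\eps)$ be the number of components of $\{\xi_k>c\}\cap\sigma$ on which $\xi_k\le c+\eps$.
We claim that for almost all $(g_2,g_3)$,
\begin{equation}\label{eq:pencil}
\ell\int_{-1}^1N_k\,d\tau\le2\int_{-C}^Cn_k(c,\eps)\,dc .
\end{equation}

The function $h^\tau$ is Morse for an open set of $\tau$ of full measure.
On each interval of this set the passes move smoothly, and the level of a pass $x$ changes with speed $t(x)$.
By the area formula, it suffices to prove the following for each fixed $c$:
\emph{there are at most $2n_k(c,\eps)$ values of $\tau$ for which $h^\tau$ is Morse and has a $(\sigma,\eps)$-low pass $x$ at level $c$ with $t(x)>0$.}

As $\tau$ increases, $h^\tau$ increases off $\sigma$ and stays fixed on $\sigma$.
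Consider the components of $\{h^\tau>c\}\cap Q$ of height at most $\eps$.
Let $\alpha(\tau)$ count those on which the maximum is attained on $\sigma$, and let $\beta(\tau)$ count those that meet $\sigma$.
Both numbers are at most $n_k(c,\eps)$.

Let $\tau<\tau'$.
In each component counted at time $\tau'$, mark a point on $\sigma$; for $\alpha$, let it be a point of maximum.
At time $\tau$, the component of the marked point is counted as well.
This gives an injection, so $\alpha$ and $\beta$ are nonincreasing.

Now suppose that at time $\tau$ there is a pass $x$ as above, with hills $H$ and $H'$.
Since $t(x)>0$, at time $\tau'$ both hills lie in one component.
In case (i), the maximum on this component is not attained on $H\cap\sigma$.
So the injection misses $H$, and $\alpha(\tau')<\alpha(\tau)$.
In case (ii), either the new component has height greater than $\eps$, or both hills are counted by $\beta(\tau)$.
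Either way the injection misses a counted hill, and $\beta(\tau')<\beta(\tau)$.
Thus $\alpha+\beta$ drops after each such $\tau$, and \eqref{eq:pencil} follows.

Define $\xi$ and $n(c,\eps)$ in the same way for $f$.
If $a,b$ are the ends of $\sigma$, then Banach's indicatrix formula gives
\[2\int_{-C}^Cn(c,\infty)\,dc=\Var_\sigma\xi+\xi(a)+\xi(b)+2C,\]
and the same holds for $\xi_k$.
By Proposition~\ref{prop:approx}(c) and the continuity theorem, $\Var_\sigma\xi_k\to\Var_\sigma\xi$, and these variations are uniformly bounded.
Hence the integrals of $n_k(c,\infty)$ over $(g_2,g_3,c)$ converge to the finite integral of $n(c,\infty)$.

The difference $n(c,\infty)-n(c,\eps)$ counts the components of height greater than $\eps$.
Unless $c$ is one of the countably many local minimum values of $\xi|_\sigma$, these components are separated by points where $\xi<c$.
In this case their number is lower semicontinuous under uniform convergence.
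By Fatou's lemma,
\[\limsup_{k\to\infty}\iiint n_k(c,\eps)\le\iiint n(c,\eps)<\infty .\]
By dominated convergence, the right side tends to zero as $\eps\to0$.
It remains to integrate \eqref{eq:pencil} over $(g_2,g_3)$.
\end{proof}

\section{Extrinsic limit}\label{sec:ext}

\begin{prop}\label{prop:ext}
For almost every $g$, the critical points of $h_g$ have finite indices and do not accumulate in $D$.
The measure $\mu^-$ is locally finite in $D$, and $K_k^\pm\cdot A_k\to\mu^\pm$ weakly in $D$.
\end{prop}

The proof uses three lemmas.
In them, local extrema are always those of the function on $D$, not of its restriction to a rectangle.

\begin{lemma}\label{lem:count}
Suppose $g\in W$ and $h_{k,g}$ is Morse on $Q$.
\begin{enumerate}
\item[(a)] The number of saddles in $Q$ that are not passes in $Q$ is at most the number of local minima in $Q$.
\item[(b)] For $\eps\in(0,\infty]$, the number of saddles in $Q$ at distance at least $\ell$ from $\partial Q$ is at most
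\[E_k(g)+\sum_\sigma N_k(g;Q,\sigma,\ell,\eps)+C(\eps),\]
where $C(\eps)$ does not depend on $k$ or $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ decrease.
Each saddle that is not a pass raises the first Betti number of $\{h_{k,g}>c\}\cap Q$ by one.
Only a local minimum can lower it, and at the end it vanishes.
This proves (a).

Assign to each pass the summit of its lower hill.
Different passes get different summits, since below the level of a pass the component of that summit contains a higher point.
At most as many summits are interior as there are local maxima.
If the summit lies on a side $\sigma$ and the hill has height at most $\eps$, then the pass is $(\sigma,\eps)$-low.

Finally, take two of these summits whose hills have height greater than $\eps$.
The higher summit is outside the hill of the lower one, so $h_{k,g}$ oscillates by more than $\eps$ on the segment between them.
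By equicontinuity, the number of such summits is bounded in terms of $\eps$.
\end{proof}

A \emph{pass level} of $h_g$ in $Q$ is a number $c_Q(a,b;h_g)$ with rational points $a,b\in Q$.
Let us call $g\in W$ \emph{generic} if
\begin{itemize}
\item $h_g$ has finitely many local extrema in $D$, and all of them are strict;
\item every $h_{k,g}$ is Morse on every rectangle;
\item disjoint rectangles have no common pass level of $h_g$.
\end{itemize}
By Lemma~\ref{lem:distinct}, almost every $g$ is generic.

A subsequence of indices $k$ is \emph{tame} for $g$ if the following holds along it.
First, $E_k(g)=E(g)$.
Second, for each $Q$, $\sigma$ and rational $\ell>0$, the numbers $N_k(g;Q,\sigma,\ell,\infty)$ are bounded, and there is $\eps\in(0,\ell)$ such that $N_k(g;Q,\sigma,\ell,\eps)=0$ for all large $k$.

\begin{lemma}\label{lem:select}
Suppose that $W_k\subset W$ has measure at least $\delta>0$ for infinitely many $k$.
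Then there are a generic $g$ and a subsequence that is tame for $g$ along which $g\in W_k$.
\end{lemma}

\begin{proof}
Enumerate the triples $(Q,\sigma,\ell)$ by $j=1,2,\dots$
By the key lemma and Markov's inequality, for the $j$-th triple there are $\eps\in(0,\ell)$, $C_j$ and $k_j$ such that the set
\[\{\,g: N_k(g;Q,\sigma,\ell,\eps)>0\ \text{ or }\ N_k(g;Q,\sigma,\ell,\infty)>C_j\,\}\]
has measure less than $\delta/2^{j+2}$ whenever $k\ge k_j$.
Remove from $W_k$ these sets for all $j$ with $k_j\le k$, and also the set $\{E_k\ne E\}$.
For infinitely many $k$ the remainder has measure at least $\delta/2$.
So the points that lie in infinitely many remainders form a set of positive measure.
Any generic point of this set will do.
\end{proof}

\begin{lemma}\label{lem:tame}
Let $g$ be generic, and pass to a subsequence that is tame for $g$.
Then the counting measures of the extrema and of the saddles of $h_{k,g}$ converge weakly in $D$ to
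\[\sum_x\max\{0,\ind_g(x)\}\,\delta_x\qquad\text{and}\qquad\sum_x\max\{0,-\ind_g(x)\}\,\delta_x\]
respectively. Both limits are locally finite.
\end{lemma}

\begin{proof}
Write $h=h_g$ and $h_k=h_{k,g}$.
Since $E_k(g)=E(g)$, for large $k$ the local extrema of $h_k$ correspond bijectively to those of $h$, have the same types, and converge to them.

By Lemma~\ref{lem:count} with $\eps=\infty$, the number of saddles of $h_k$ in each compact set is bounded.
So it suffices to identify an arbitrary partial limit $\sum_xj(x)\delta_x$ of their counting measures.
Fix $x\in D$, and set $c=h(x)$ and $j=j(x)$.
Let $U$ be a rectangle that contains $x$ in its interior and contains no local extrema of $h$, except possibly $x$.

\smallskip
\emph{Step 1: if $x$ is a local extremum, then $j=0$.}
Say $x$ is a maximum; a minimum is treated by changing the sign.
Shrink $U$ so that $h<c$ on $\partial U$.
For large $k$, the function $h_k$ has one local maximum and no local minima in $U$.
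By Lemma~\ref{lem:count}(a), a saddle converging to $x$ would be a pass in $U$.
Its level would exceed $\max_{\partial U}h_k$, so both its hills would contain local maxima, a contradiction.

\smallskip
From now on $x$ is not a local extremum, and we have to show that $\asc(x)=j+1$.
For large $k$, the function $h_k$ has no local extrema in $U$.
So, in any rectangle $V\subset U$, every saddle is a pass and every summit lies on $\partial V$.

\smallskip
\emph{Step 2: $\asc(x)\ge j+1$.}
This is clear if $j=0$.
Otherwise, take any rectangle $V\subset U$ with $x$ in its interior, and consider the $j$ saddles converging to $x$.
By tameness and condition (i), there is $\eps>0$ such that all their hills in $V$ have height greater than $\eps$ for large $k$.
Mark the summits of these hills.

Let $c_k$ be the highest level of the $j$ saddles.
Then $c_k\to c$, and $h_k>c_k$ at the marked points for large $k$.
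As $b$ decreases from $c_k$, the number of components of $\{h_k>b\}\cap U$ that contain marked points drops at each of the $j$ levels, because the saddles are passes in $U$ as well.
Hence some $j+1$ marked points lie in different components of $\{h_k>c_k\}\cap U$.

Passing to a partial limit, we get $j+1$ points in $V$ where $h\ge c+\eps$, and they lie in different components of $\{h>c\}\cap U$.
So $\asc(U,V)\ge j+1$ for all $V$.

\smallskip
The next two steps use the following observation.
Let $R$ be a rectangle cut from $U$ by a line, and let $\sigma$ be its side on this line.
\begin{itemize}
\item[$(\ast)$] A pass in $U$ that lies in $R\setminus\sigma$ is a pass in $R$. Each of its hills in $R$ either meets $\sigma$ or coincides with the corresponding hill in $U$.
\end{itemize}

\emph{Step 3: $\asc(U,V)$ is finite for each rectangle $V$ around $x$ in the interior of $U$.}
Choose $m$ points of $V$ in different components of $\{h>c\}\cap U$.
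For large $k$, they lie in different components of $\{h_k>c+\sup|h_k-h|\}\cap U$.
These components merge as the level decreases.
So $h_k$ has $m-1$ passes in $U$ such that each of their hills contains one of the chosen points.

Fix a rectangle $V'$ in the interior of $U$ that contains $V$ in its interior.
The passes in $V'$ are saddles, so their number is bounded.
The lines through the sides of $V$ cut from $U$ four rectangles $R$ that lie beyond these sides.
Each remaining pass lies in one of them, at distance at least $\ell$ from the cut $\sigma$, where $\ell>0$ depends only on $V$ and $V'$.
By $(\ast)$, both its hills in $R$ meet $\sigma$, so it is $(\sigma,\infty)$-low.
By tameness, the number of such passes is bounded too.
Thus $m$ is bounded.

\smallskip
\emph{Step 4: $\asc(x)\le j+1$.}
By Step 3, $m=\inf_V\asc(U,V)$ is the number of components of $\{h>c\}\cap U$ that have $x$ in their closure.
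Since $U$ can be taken arbitrarily small, it suffices to show that $m\le j+1$.
We may assume that $m\ge2$.

Steps 3 applies to smaller rectangles as well.
So, for each rectangle $V\subset U$ around $x$, at least two components of $\{h>c\}\cap V$ have $x$ in their closure.
Therefore $c$ is a pass level of $h$ in every such $V$.

Choose a point in each of the $m$ components in $U$.
For any two of them, $c_U(a,b;h)=c$.
As in Step 3, we get $m-1$ passes of $h_k$ in $U$ whose hills contain chosen points.
Their levels converge to $c$, so their hills have heights greater than some fixed $\eps_0>0$.
We claim that all these passes converge to $x$.
It then follows that they are saddles, and so $j\ge m-1$.

Suppose that, along a subsequence, one of them converges to $x'\ne x$.
Separate $x$ strictly from $x'$ by a line of our family, and let $R\ni x'$ be the rectangle it cuts from $U$, with side $\sigma$ on the line.
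Choose a rational $\ell>0$ less than both $\eps_0$ and the distance from $x'$ to $\sigma$, and take $\eps<\ell$ as in the definition of tameness.

By $(\ast)$, each hill of our pass in $R$ meets $\sigma$ or has height greater than $\eps$.
The pass is not $(\sigma,\eps)$-low, so by (ii) both hills have height greater than $\eps$.
Partial limits $a,b\in R$ of their summits satisfy
\[h(a),h(b)\ge c+\eps\qquad\text{and}\qquad c_R(a,b;h)=c.\]
The last equality remains true after $a$ and $b$ are moved to nearby rational points.
So $c$ is a pass level both in $R$ and in a small rectangle $V$ around $x$ that is disjoint from $R$.
This contradicts the genericity of $g$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ext}]
If the first statement failed on a set of positive measure, we could take this set as $W_k$ in Lemma~\ref{lem:select} and contradict Lemma~\ref{lem:tame}.

Fix a continuous function $\eta\ge0$ with compact support in $D$.
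Set
\[I^\pm(g)=\sum_x\eta(x)\max\{0,\pm\ind_g(x)\},\]
and define $I_k^\pm$ in the same way for $f_k$.
The same two lemmas, applied to $W_k=\{|I_k^\pm-I^\pm|>\delta\}$, show that $I_k^\pm\to I^\pm$ in measure on $W$.

Cover the support of $\eta$ by the interiors of finitely many rectangles.
By Lemma~\ref{lem:count}(b), Proposition~\ref{prop:approx}(b) and the key lemma, the functions $I_k^\pm$ are uniformly integrable.
So they converge in $L^1(W)$.
Since they depend only on the direction of $g$, they converge in $L^1(\Sph^2)$ as well.
That is,
\[\int\eta K_k^\pm\,dA_k\to\int\eta\,d\mu^\pm<\infty.\qedhere\]
\end{proof}

\section{Isoperimetric lemma}\label{sec:iso}

Fix a smaller open round disc $D'\Subset D$ centered at $o$.
In the next lemma, the boundary curves are not required to lie on the approximating graphs.

\begin{lemma}\label{lem:iso}
Let $G_k\subset D'$ be simply connected domains whose Riemann maps $\psi_k\colon\DD\to G_k$ extend continuously to $\bar\DD$.
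Let $b_k\colon\Sph^1\to\RR$ be functions such that
\[\sup_{\Sph^1}|b_k-f\circ\psi_k|\to0\qquad\text{and}\qquad\limsup\Var_{\Sph^1}(\psi_k,b_k)\le L,\]
where $(\psi_k,b_k)$ is regarded as a map to $\RR^3$.
If $\mu^+(G_k)\le\beta<2\pi$ for all $k$, then
\[(4\pi-2\beta)\cdot\limsup A_k(G_k)\le L^2 .\]
\end{lemma}

\begin{proof}
Extend $b_k$ harmonically to $\DD$, and restrict $(\psi_k,b_k)$ to a circle of radius close to $1$.
This is a convolution with the Poisson kernel, so it does not increase the variation.
Thus we may assume that $G_k$ and $b_k$ are smooth and that $\mu^+(\bar G_k)\le\beta$.

Pass to a subsequence realizing the upper limit, along which the curves $\partial G_k$, parametrized with constant speed, converge uniformly to a rectifiable curve $\Gamma$.
Let $G$ be the set of points around which $\Gamma$ has nonzero winding number.
For large $k$, the domain $G_k$ contains any given compact subset of $G$ and lies in any given neighborhood of the compact set $G\cup\Gamma$.
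Hence
\[\limsup A_k(G_k)\le A(G\cup\Gamma)=A(G).\]

Regard $b_k$ as a function on $\partial G_k$, and extend it to a smooth function $w_k$ on $\bar G_k$ with $\sup|w_k-f|\to0$.
Lemma~\ref{lem:taut} gives smooth graphs $u_k$ over $\bar G_k$ with the same boundary curves, such that $\sup|u_k-f|\to0$ and $\int K^+\le\beta+o(1)$.
By semicontinuity, $A(G)\le\liminf\area(u_k)$.
It remains to apply Alexandrov's inequality to these graphs.
\end{proof}

\section{Intrinsic limit}\label{sec:int}

In this section we assume that $o$ is not a spike and that $D$ was chosen so small that $\mu^+(D)<2\pi$.

Let $\pi_k\colon\bar\DD\to\bar D'$ be a diffeomorphism such that $\pi_k(0)=o$ and $s_k\circ\pi_k$ is conformal.
Denote by $e^{\varphi_k}|dz|$ the induced length element, and by $\omega_k^\pm$ the pullbacks of $K_k^\pm\cdot A_k$.
By Proposition~\ref{prop:ext}, the masses of $\omega_k^\pm$ are bounded, and we may assume that $\omega_k^+(\bar\DD)\le\beta_0<2\pi$.

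\begin{lemma}\label{lem:compact}
After passing to a subsequence, the following holds.
\begin{enumerate}
\item[(a)] $\varphi_k\to\varphi$ in $L^1_{\mathrm{loc}}(\DD)$, and $X=(\DD,e^\varphi|dz|)$ has bounded integral curvature. Its curvature $\omega$ is the weak limit of $\omega_k=\omega_k^+-\omega_k^-$ in $\DD$.
\item[(b)] If circular arcs $Z_k$ converge to a circular arc $Z\subset\DD$, then $\int_{Z_k}e^{\varphi_k}\to\int_Ze^\varphi$.
\item[(c)] The maps $\pi_k$ converge locally uniformly to a map $\pi_\infty\colon X\to\bar D'$, and $s\circ\pi_\infty$ does not increase lengths of curves.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\omega_k^\pm$ converge weakly on $\bar\DD$.
Write $\varphi_k=P\omega_k+\chi_k$ with harmonic $\chi_k$.
The potentials converge in $L^1(\DD)$, and also in $L^1$ along the arcs in (b), since the logarithmic kernel depends continuously on its pole in these spaces.
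Choose $q>1$ with $q\beta_0<2\pi$.
By \eqref{eq:jensen}, the functions $e^{P\omega_k}$ are uniformly bounded in $L^q$ on segments and circular arcs.

The areas $\int e^{2\varphi_k}$ are bounded.
By the mean value property and Jensen's inequality, $\chi_k$ is locally uniformly bounded above.
So a subsequence converges locally uniformly, either to a harmonic function or to $-\infty$.

Assume the latter, and let $\rho$ be the radius of $D'$.
Each radius of $\DD$ has $\varphi_k$-length at least $\rho$.
For fixed $r<1$ and large $k$, its part outside $\{|z|<r\}$ therefore has $\varphi_k$-length at least $\rho/2$.
By the Cauchy--Schwarz inequality, the area is at least $\pi r\rho^2/(2(1-r))$.
This is impossible for $r$ close to $1$.

So $\chi_k$ converges to a harmonic function.
This gives (a), and (b) follows from the $L^q$ bound.
The maps $s_k\circ\pi_k$ do not increase $\varphi_k$-distances, so (c) follows from the convergence theorem and the Arzel\`a--Ascoli theorem.
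\end{proof}

Denote by $d$ the length metric of the graph of $f$.
The idea of excluding shortcuts by a sharp isoperimetric inequality is taken from Lytchak and Wenger \cite{LW}.

\begin{lemma}\label{lem:shortcut}
Let $z\in X$ and $\omega\{z\}=0$.
\begin{enumerate}
\item[(a)] The point $z$ is isolated in its fiber of $\pi_\infty$.
\item[(b)] If in addition $\mu^+\{\pi_\infty z\}=0$, then
\[\liminf_{y\to z}\frac{d(\pi_\infty z,\pi_\infty y)}{|z-y|_X}\ge1 .\]
\end{enumerate}
\end{lemma}

\begin{proof}
First, $X$ is almost Euclidean near $z$ in the following sense.
There are numbers $\lambda(r)>0$ such that, as $r\to0$, the functions
\[v\mapsto e^{\varphi(z+rv)}/\lambda(r)\]
converge to $1$ in $L^2$ on each disc, and in $L^1$ on segments and circles, uniformly over those in a bounded set.

Indeed, choose $R=R(r)\to\infty$ so slowly that $Rr\to0$ and $m\log R\to0$, where $m$ is the $|\omega|$-measure of the disc of radius $Rr$ around $z$.
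On bounded sets of $v$, the harmonic term and the potential of the mass outside this disc have oscillation tending to zero.
Up to a constant, the rest of $\varphi(z+rv)$ is the potential of a measure of total variation $m$ on $\{|v|\le R\}$.
It tends to zero in $L^1$ on the sets listed above.
By \eqref{eq:jensen}, its exponential is eventually bounded there in each $L^q$.
This proves the claim.

In particular, $|z-y|_X\le(1+o(1))r\lambda(r)$ for $r=|z-y|$.
Suppose that (a) or (b) fails.
Then for some $\theta<1$ there are points $y\ne z$ arbitrarily close to $z$ and arcs $\gamma$ from $\pi_\infty z$ to $\pi_\infty y$ such that $s\circ\gamma$ has length
\[l\le\theta\, r\lambda(r),\qquad r=|z-y|.\]
In case (a), $\gamma$ is a single point; in case (b), we may take it simple or a single point.

Fix $M>1$ and $\beta\in(0,2\pi)$, and then such a point $y$ with small $r$.
Let $B$ be the closed Euclidean disc of radius $r$ around $z$.

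Join $\pi_kz$ to $\gamma$ by a shortest segment, and then join $\pi_ky$ to the union by a shortest segment.
The lengths of both segments tend to zero as $k\to\infty$.
The resulting tree contains a simple arc from $\pi_kz$ to $\pi_ky$.
Follow it until it first meets $\pi_k(\partial B)$, and pull it back by $\pi_k$.
We get a simple arc $\alpha_k\subset B$ from $z$ to a point $y_k\in\partial B$.

Let $Z_k$ be a circle of radius $Mr$ through $z$ and $y_k$.
Follow its long arc from $y_k$ toward $z$ until it first returns to $\alpha_k$, and then follow $\alpha_k$ back to $y_k$.
We get a Jordan curve that coincides with $Z_k$ outside $B$.
So it surrounds all points that are inside $Z_k$ and outside $B$.
Let $G_k$ be the $\pi_k$-image of the domain it bounds.

In case (a), if $\pi_\infty z\in G_k$, then slit $G_k$ along a shortest segment from $\pi_\infty z$ to $\partial G_k$.
Since $\gamma$ is a point, the length of the slit tends to zero.
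In both cases, for small $r$ and large $k$, the domain $G_k$ lies in a neighborhood $N$ of $\pi_\infty z$ with $\mu^+(N\setminus\{\pi_\infty z\})\le\beta$.
Hence $\mu^+(G_k)\le\beta$.

Define boundary values $b_k$ to be $f_k$ on the part coming from $Z_k$, and $f$ on the part coming from $\gamma$.
On each short segment, including the slit, take a constant equal to a value of $f$ on this segment.
There are boundedly many jumps, and their sizes tend to zero.

Pass to a subsequence along which $y_k$ and $Z_k$ converge.
Let $Z$ be the limit of the long arcs, and let $B'$ be the disc bounded by the limit circle.
Lemmas~\ref{lem:iso} and \ref{lem:compact}, together with Fatou's lemma, give
\[(4\pi-2\beta)\int_{B'\setminus B}e^{2\varphi}\le\Bigl(\int_Ze^\varphi+l\Bigr)^2 .\]
The Euclidean area of $B'\setminus B$ is at least $\pi(M^2-1)r^2$, and the Euclidean length of $Z$ is at most $(2\pi M-1)r$.
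Divide by $(r\lambda(r))^2$, let $r\to0$, and then let $\beta\to0$.
We get
\[2\pi\sqrt{M^2-1}\le2\pi M-1+\theta ,\]
which is false for large $M$.
\end{proof}

\section{Proof assembling}\label{sec:proof}

\begin{proof}[Proof of the main theorem]
Part (a) follows from Proposition~\ref{prop:ext}, applied to a countable cover of $\Sigma$.
To prove (b), assume that $o$ is not a spike, and consider the map $\pi_\infty\colon X\to\bar D'$ from Lemma~\ref{lem:compact}.

\smallskip
\emph{The map $\pi_\infty$ is injective.}
The measure $\omega$ has countably many atoms.
So, by Lemma~\ref{lem:shortcut}(a), each fiber of $\pi_\infty$ is countable.
Suppose $\pi_\infty z=\pi_\infty y$ and $z\ne y$.
Choose a small circle $Z$ around $z$ that separates it from $y$ and avoids their fiber.
For large $k$, the segment $[\pi_kz,\pi_ky]$ misses $\pi_k(Z)$.
But this Jordan curve separates the ends of the segment, a contradiction.

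By invariance of domain, $\pi_\infty$ is a homeomorphism onto an open neighborhood of $o$.

\smallskip
\emph{The map $s\circ\pi_\infty$ preserves lengths.}
Let $\gamma$ be a simple arc in $X$ whose image in $\Sigma$ is rectifiable.
Parametrize it by the length of the image.
Lemma~\ref{lem:shortcut}(b) applies at all but countably many of its points.
So $\gamma$ is a continuous curve whose upper metric derivative is at most $1$ outside a countable set.
Hence it is $1$-Lipschitz.

Every path with distinct ends contains a simple arc with the same ends.
Therefore the distance in $X$ between the ends of any path is at most the length of its image.
Applying this to subpaths, we see that $s\circ\pi_\infty$ does not decrease lengths.
By Lemma~\ref{lem:compact}(c), it does not increase them either.

Thus $s\circ\pi_\infty$ is a local isometry for the length metrics, and $\Sigma$ has bounded integral curvature near $o$.

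\smallskip
\emph{The curvatures agree.}
Let $\eta$ be a continuous function with compact support in $\pi_\infty(X)$.
Choose a closed disc $B\subset\DD$ such that this support lies in the image of its interior.
For large $k$, the curve $\pi_k(\partial B)$ surrounds the support as well.
So the functions $\eta\circ\pi_k$ vanish outside $B$ and converge uniformly to $\eta\circ\pi_\infty$.
By Lemma~\ref{lem:compact}(a) and Proposition~\ref{prop:ext},
\[\int\eta\circ\pi_\infty\,d\omega=\lim\int\eta\circ\pi_k\,d\omega_k=\lim\int\eta K_k\,dA_k=\int\eta\,d(\mu^+-\mu^-).\qedhere\]
\end{proof}

\section{Saddle surfaces and other cases}\label{sec:last}

\parbf{Saddle surfaces.}
Height functions on a saddle surface have no strict local extrema.
So $\mu^+=0$, there are no spikes, and the main theorem gives $\omega=-\mu^-$.
A metric of bounded integral curvature is flat exactly when $\omega=0$.
This proves Corollary~\ref{cor:saddle}.

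Metric-minimizing discs in $\RR^3$ are saddle \cite{PS}.
So the corollary computes the curvature of those that are graphs of finite area.

\parbf{Limits of smooth graphs.}
Our hypotheses describe exactly the closure of the smooth graphs with the corresponding bounds.

\begin{prop}
The graph of a continuous function satisfies the hypotheses of the main theorem if and only if it is locally a uniform limit of smooth graphs with bounded area and bounded $\int K^+$.
\end{prop}

\begin{proof}
One direction is Proposition~\ref{prop:approx}.
Conversely, the area over an open set is lower semicontinuous.
So is $\mu^+$, by Fatou's lemma and the stability of strict local extrema.
\end{proof}

Such a limit satisfies the Gauss formula for its own length metric.
This holds even if the smooth metrics converge to a different one, as they do for $f_k(y)=\tfrac1k\sin(ky_1)$.

\parbf{Positive and negative parts.}
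If $\Sigma$ is $C^1$, then a point can be critical only for its two normal directions.
So $\mu^+$ and $\mu^-$ are concentrated on disjoint sets, and they are the positive and negative parts of $\omega$.
In general they may overlap.
For example, for large $n$ both measures have an atom at the apex of the cone given in polar coordinates by $f=r(2+\sin n\vartheta)$.

\parbf{What is not covered.}
The obstacles in Lemma~\ref{lem:taut} are obtained by shifting the surface up and down.
This needs both the graph structure and codimension one.
So our argument does not treat arbitrary parametrized surfaces, such as the general saddle discs discussed in \cite{PS}, nor surfaces in $\RR^n$ for $n\ge4$.
We expect the formula to hold for them as well, but we have no proof.

\end{document}
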